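# Incompleteness of modified wave operators for the defocusing nonlinear Schrödinger equation with subcritical long-range nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing nonlinear Schrödinger equation (NLS) on $\mathbb R^d$ with nonlinearity $|u|^{2\sigma}u$, in any dimension and in the whole subcritical long-range regime $0<\sigma<1/d$. We prove that a solution is not determined by its asymptotic behavior, whatever finite amount of smoothness and spatial decay is imposed. For all $k$ and $n$, there is an $n$-parameter family of distinct solutions in $H^k\cap\mathcal FH^k$ whose differences tend to zero in $H^k$ as $t\to\infty$. Hence no modified wave operator is onto such a space, for any choice of phase correction. For $\sigma>1/(2d)$, the whole family scatters to a single profile of the usual form. The solutions carry many dark solitons with a common asymptotic speed. The proof combines an expansion of arbitrary order with a modified energy estimate whose loss is independent of the number of solitons.

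## 1. Introduction

This paper concerns large solutions of
$$i\partial_tu+\tfrac12\Delta u=\lambda|u|^{2\sigma}u,\qquad x\in\mathbb R^d,\quad \lambda>0,\quad 0<\sigma<1/d.\tag{1.1}$$
The Cauchy problem is globally well-posed in $L^2$ and $H^1$ [21, 5]. We write $\Sigma^k=H^k\cap\mathcal FH^k$, where $\|f\|_{\mathcal FH^k}=\|\langle x\rangle^kf\|_{L^2}$.

For $\sigma\le1/d$, the free evolution does not describe the solutions at large times [2]. When $1/(2d)<\sigma<1/d$, it is replaced by
$$u_{\mathrm p,+}(t,x)=(it)^{-d/2}e^{\frac{i|x|^2}{2t}}\,\widehat{u_+}(x/t)\,e^{-i\gamma(t)|\widehat{u_+}(x/t)|^{2\sigma}},\qquad \gamma(t)=\frac{\lambda t^{1-d\sigma}}{1-d\sigma}.\tag{1.2}$$
Smaller powers need further corrections. A modified wave operator $W_+$ assigns to $u_+$ the initial value of a solution asymptotic to the corresponding profile. It is *complete* on a space of initial data if its range contains that space. In that case final states parametrize all solutions, and the scattering operator $W_+^{-1}\circ W_-$ can be formed.

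This picture is correct on $\Sigma^1$ for energy-subcritical powers above the Strauss exponent [5, Chapter 7]. For $\sigma=1/d$, the small-data theory goes back to Ozawa [18] and Hayashi–Naumkin [10], and large final states are treated for $d\le3$ in [20]. For $d=\sigma=1$, the formula of Deift–Zhou [7] recovers the reflection coefficient from the asymptotic profile. Thus every $\Sigma^1$ solution of the cubic equation is determined by its final state.

For $\sigma<1/d$, Hayashi–Kaikina–Naumkin [9] studied small, analytic, non-vanishing Cauchy data in one dimension. Shen–Wu [19] constructed modified wave operators for all $d$ and $\sigma$, for small, analytic, non-vanishing final states. Kawamoto–Mizutani [11] constructed them for large final states in weighted $L^2$ spaces when $d=1$ and $2/\sqrt7<\sigma<1$. Miyazaki [16] proved modified scattering for small $\mathcal FH^2$ data when $d=1$ and $4/5<\sigma<1$. For arbitrary $\Sigma^1$ data, the rescaled density converges weakly [4].

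These results raise the question whether the wave operators can be extended so as to parametrize all sufficiently regular solutions. We show that this is impossible for every subcritical power in every dimension.

### 1.1. Main result

**Theorem 1.1.** *Let $d\ge1$, $\lambda>0$, $0<\sigma<1/d$, and let $k,n\ge1$ be integers. There exist $T\ge1$ and radial global solutions $u_\alpha$ of (1.1), $\alpha\in[0,1]^n$, with the following properties.*

1. *$u_\alpha\in C([T,\infty),\Sigma^k)$ and $\|u_\alpha(t)\|_{L^\infty}\lesssim t^{-d/2}$ for $t\ge T$. The map $\alpha\mapsto u_\alpha(T)\in\Sigma^k$ is continuous and injective.*
2. *For all $\alpha,\alpha'$ and $0\le s<1/2$, as $t\to\infty$,*
$$\|u_\alpha(t)-u_{\alpha'}(t)\|_{H^k}\lesssim t^{-d\sigma/4},\qquad \|e^{-it\Delta/2}\{u_\alpha(t)-u_{\alpha'}(t)\}\|_{\mathcal FH^s}\to0.$$
3. *If $\sigma>1/(2d)$, there is $u_+\in L^2$ such that $\|u_\alpha(t)-u_{\mathrm p,+}(t)\|_{L^2}\to0$ for every $\alpha$. The function $\widehat{u_+}$ is bounded, and is smooth and nonzero off the unit sphere. The states $u_+$ arising in this way are dense among radial $L^2$ functions.*

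A time translation gives a family with properties (1) and (2) and initial time $0$. This has the following consequence for arbitrary asymptotic profiles.

**Corollary 1.2.** *Let $\mathcal U$ be any set. To each $u_+\in\mathcal U$ attach an $L^2$-valued profile $u_{\rm as}[u_+](t)$, so that the difference of the profiles of two distinct elements does not tend to zero in $L^2$. Let $W_+:\mathcal U\to L^2$ be any map such that the solution with $u(0)=W_+(u_+)$ satisfies $\|u(t)-u_{\rm as}[u_+](t)\|_{L^2}\to0$. Then there is no $k$ for which the range of $W_+$ contains $\Sigma^k$.*

Indeed, the range contains at most one member of each family.

**Remark 1.3.** The index $k$ may be arbitrarily far above the scale-critical weight $1/\sigma-d/2$, so the non-uniqueness is not caused by rough data. By [7], the restriction $\sigma<1$ cannot be relaxed to $\sigma\le1$ when $d=1$.

**Remark 1.4.** The uniqueness statements of [11, 19] require convergence in stronger topologies and are consistent with Theorem 1.1. In our families, $t^{d/2}\|u_\alpha(t)-u_{\alpha'}(t)\|_{L^\infty}$ does not tend to zero. We do not claim that some solution has no final state, and we make no assertion about $t\to-\infty$ or about Schwartz data.

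### 1.2. Pseudo-conformal transformation

Put
$$\kappa=\frac2{d\sigma}-1,\qquad \nu=\kappa-1>0,\qquad \tau=\Big(\frac{\kappa+1}t\Big)^{d\sigma/2},\qquad \varepsilon=\tau^\kappa,\qquad h=\frac\varepsilon\tau=\tau^\nu.$$
Multiplying $u$ by a constant, we may assume $\lambda(\kappa+1)^{2-d\sigma}=1/\sigma$. The substitution
$$u(t,x)=(it)^{-d/2}e^{\frac{i|x|^2}{2t}-i\gamma(t)}\,\overline{v(\tau,x/t)}\tag{1.3}$$
turns (1.1) into
$$i\varepsilon\partial_\tau v+\tfrac{\varepsilon^2}2\Delta v=G(|v|^2)v,\qquad G(\rho)=\frac{\rho^\sigma-1}\sigma.\tag{1.4}$$
The profile (1.2) becomes $\varphi e^{iG(|\varphi|^2)/(\nu h)}$ with $\varphi=\overline{\widehat{u_+}}$. The condition $\sigma>1/(2d)$ is equivalent to $\nu<2$.

Write $r=|x|$, $S=\{r=1\}$ and $L=k+d$. Fix smooth real radial functions $\psi_*,\theta_*$ which vanish near $S$, with $\psi_*=-2L\log r$ and $\theta_*=0$ for large $r$.

**Theorem 1.5.** *There are $\tau_0>0$ and bounded radial solutions $v_\alpha\in C((0,\tau_0],\Sigma^k)$ of (1.4), $\alpha\in[0,1]^n$, such that $\alpha\mapsto v_\alpha(\tau_0)$ is continuous and injective and, as $\tau\to0$,*
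$$\sum_{j+|\iota|\le k}\|\langle x\rangle^j(\varepsilon\partial)^\iota(v_\alpha-v_{\alpha'})\|_{L^2}\lesssim\tau^{1/2},\qquad \|v_\alpha-v_{\alpha'}\|_{H^s}\to0\quad(s<\tfrac12).\tag{1.5}$$
*If $\nu<2$, then $v_\alpha-\varphi e^{iG(|\varphi|^2)/(\nu h)}\to0$ in $L^2$ for a bounded $\varphi$ which is smooth and nonzero off $S$. One can arrange that $\varphi$ is arbitrarily close to $e^{\psi_*/2+i\theta_*}$ in $L^2$.*

Under (1.3), $\nabla$ acts on $\bar v$ as $ix+t^{-1}\nabla$, and $t^{-1}\le\varepsilon$. Also $\|e^{-it\Delta/2}u\|_{\mathcal FH^s}=\|v\|_{H^s}$. Since the functions $e^{\psi_*/2+i\theta_*}$ are dense among radial $L^2$ functions, Theorem 1.5 implies Theorem 1.1.

We now describe the proof. At density one, (1.4) has sound speed one and supports dark solitons of width $\varepsilon$. Since $\varepsilon\ll\tau$, any number $N$ of solitons fits into the sound cone $|r-1|<\tau$. This is where subcriticality is used. We let them issue from $S$ at $\tau=0$ with speeds $\beta_1<\dots<\beta_N$.

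Our approximate solution of order $M$ depends on these speeds, outside $|r-1|\le2\tau$, only through finitely many numbers. Their count does not depend on $N$. The linearized flow loses a power of $\tau$ which is also independent of $N$, so a single $M$ produces exact solutions for all $N$. For large $N$ there are then more speeds than numbers to be matched.

Several tools come from earlier work. Expansions for solitons in slowly varying media go back to Maslov–Omel'yanov [15], and the shelves emitted by dark solitons are studied formally in [1]. The expansion away from $S$ is of the Fuchsian type used in [19]. There our energy is a variant of that of [11]. Near the solitons we add localized momenta as in [14, 3] and use the stability criterion of [8, 13]. Overcoming a polynomial loss by a very accurate approximation is familiar from blow-up constructions such as [12]. The use of non-vanishing tails follows [6].

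### 1.3. Organization of the paper

Section 2 constructs the solutions with $N$ solitons. Sections 2.1–2.3 give the approximation, Section 2.4 the energy estimate, and Section 2.5 the nonlinear argument. Section 3 selects the families in Theorem 1.5. Appendix A proves two lemmas on the linear acoustic system.

## 2. Proof of Theorem 1.5: Existence

The letter $C$ denotes constants depending **only** on $d,\sigma$ and $\sup\psi_*$. Constants in $\lesssim$, the rate in $o(1)$ as $\tau\to0$, and the small number $\tau_0$ may depend on all parameters, including $N$ and $M$. They are locally uniform in the speeds. We write $A\prec B$ if $|A|\lesssim|\log\tau|^cB$ for some $c$.

Set $y=(r-1)/\tau$ and $K=4L$. Let $X$ be the space of radial functions with norm $\|w\|_{\Sigma^K}+\|\nabla w\|_{\Sigma^K}$. Section 2.1 provides a compact interval $I\subset(0,1)$ and soliton densities $\rho_\beta$. Let $\mathcal O_N$ be the set of $\boldsymbol\beta=(\beta_1<\dots<\beta_N)$ with entries in the interior of $I$.

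**Proposition 2.1.** *There is an integer $m_0$, independent of $N$, and for each $N$ a smooth map $\Gamma:\mathcal O_N\to\mathbb R^{m_0}$ with the following property. For $\boldsymbol\beta$ in any compact subset of $\mathcal O_N$, equation (1.4) has solutions $v_{\boldsymbol\beta}=V_{\boldsymbol\beta}+w_{\boldsymbol\beta}\in C((0,\tau_0],\Sigma^k)$ such that:*

1. *$\|w_{\boldsymbol\beta}\|_X\le\tau$, and $v_{\boldsymbol\beta}(\tau_0)\in\Sigma^k$ is continuous in $\boldsymbol\beta$.*
2. *$|V_{\boldsymbol\beta}|\sim\langle x\rangle^{-L}$, $\;|(\varepsilon\partial)^\iota V_{\boldsymbol\beta}|\lesssim|V_{\boldsymbol\beta}|$, and $\int_{|y|\le2}|\nabla V_{\boldsymbol\beta}|\,dx\prec1$.*
3. *The restriction of $V_{\boldsymbol\beta}$ to $|y|\ge2$ depends only on $\Gamma(\boldsymbol\beta)$.*
4. *Uniformly for $|y|\le2$, with $Y_j(\tau)\to\beta_j$,*
$$|V_{\boldsymbol\beta}|^2=1+\sum_{j=1}^N\Big\{\rho_{\beta_j}\Big(\frac{y-Y_j}h\Big)-1\Big\}+o(1).$$

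We seek $V=e^{\psi/2+i\theta}$ and put $\rho=e^\psi$, $\Theta=h\theta$ and $U=\varepsilon\theta_r=\Theta_y$. Let $D=\tau\partial_\tau$ at fixed $x$. Then
$$i\varepsilon V_\tau+\tfrac{\varepsilon^2}2\Delta V-G(\rho)V=RV,\qquad R=\tfrac{ih}2R_1-R_2,\tag{2.1}$$
where
$$\begin{aligned}R_1&=D\psi+\tau^2(\Delta\Theta+\nabla\psi\cdot\nabla\Theta),\\ R_2&=(D-\nu)\Theta+G(e^\psi)+\tfrac{\tau^2}2|\nabla\Theta|^2-\tfrac{\tau^2h^2}4\big(\Delta\psi+\tfrac12|\nabla\psi|^2\big).\end{aligned}\tag{2.2}$$

### 2.1. Dark solitons

For functions $\psi,U$ of $z\in\mathbb R$ and a number $b$, define
$$J=\rho(U-b),\qquad \mathcal B=\tfrac12U^2-bU+G(\rho)-\tfrac14\psi_{zz}-\tfrac18\psi_z^2.$$
A dark soliton of speed $\beta\in(0,1)$ solves $J=-\beta$, $\mathcal B=0$ with $b=\beta$, and has $(\psi,U)\to0$ at infinity. One integration gives
$$U=\beta(1-\rho^{-1}),\qquad \rho_z^2=4(\rho-1)^2(\Xi(\rho)-\beta^2),\qquad \Xi(\rho)=2\rho\int_0^1\frac{(1-s)\,ds}{(1-s+s\rho)^{1-\sigma}}.$$
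Here $\Xi'>0$, $\Xi(0+)=0$ and $\Xi(1)=1$. So there is a unique nonconstant even solution $(\psi_\beta,U_\beta)$. It decays exponentially and is smooth in $\beta$. Its density satisfies $0<\rho_\beta<1$, and $\rho_\beta'>0$ for $z>0$.

The momentum
$$P(\beta)=\int(\rho_\beta-1)U_\beta\,dz=\beta\int_{\Xi^{-1}(\beta^2)}^1\frac{(1-\rho)\,d\rho}{\rho\sqrt{\Xi(\rho)-\beta^2}}$$
is positive and tends to $0$ as $\beta\to1$. We can therefore fix a nontrivial compact interval $I\subset(0,1)$ on which $P'<0$.

In this subsection we drop the index $\beta$ and put $W=U-\beta$. The variations of $J,\mathcal B$ in the direction $(\dot\psi,\dot U)=(2f,\mathsf u)$, with $b$ fixed, are
$$\dot J=\rho(\mathsf u+2Wf),\qquad \dot{\mathcal B}=\mathsf Lf+W(\mathsf u+2Wf),\qquad \mathsf Lf=-\frac{(\rho f_z)_z}{2\rho}+2(\rho^\sigma-W^2)f.$$
Fix a nonzero odd $\mathsf k\in C_c^\infty(\mathbb R)$ with $z\mathsf k\ge0$, and set
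$$Q_\beta(f,\mathsf u)=\int\big(\tfrac12f_z^2+\tfrac12\mathsf u^2+2\rho^\sigma f^2+2Wf\mathsf u\big)\rho\,dz,$$
$$\mathsf p(f,\mathsf u)=\int\big((\rho-1)\mathsf u+2\rho Uf\big)dz,\qquad \mathsf l(f)=\int f\mathsf k\rho\,dz.$$

**Lemma 2.2.** *Let $\beta\in I$.*

1. *There is $A=A(\sigma)$ such that $\|f\|_{H^1}^2+\|\mathsf u\|_{L^2}^2\le C(Q_\beta+A\mathsf p^2+A\mathsf l^2)$.*
2. *Let $E_1,E_2$ be Schwartz functions with*
$$\int E_1\,dz=0,\qquad \int\big((\rho-1)E_2'+UE_1\big)dz=0.\tag{2.3}$$
*Then $\dot J_z=E_1$, $\dot{\mathcal B}=E_2$ has a Schwartz solution, which depends smoothly on $\beta$ if the data do.*

*Proof.* The operator $\mathsf L$ is self-adjoint on $L^2(\rho\,dz)$, with essential spectrum $[2(1-\beta^2),\infty)$. Translation invariance gives $\mathsf L\psi_z=0$, and $\psi_z$ has exactly one zero. Hence $\mathsf L$ has one negative eigenvalue and a simple kernel. In $L^2(\rho\,dz)$ we have $Q_\beta=\frac12\|\mathsf u+2Wf\|^2+\langle\mathsf Lf,f\rangle$. So $Q_\beta$ has index one and kernel spanned by $Z=(\psi_z/2,U_z)$.

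For $Z'=(\partial_\beta\psi/2,\partial_\beta U)$ we have $\dot J=\rho-1$ and $\dot{\mathcal B}=U$. Thus $2Q_\beta(Z',\cdot)=\mathsf p$ and $2Q_\beta(Z')=P'<0$. Therefore $Q_\beta\ge0$ on $\ker\mathsf p$, with equality only on $\mathbb RZ$. Moreover $\mathsf l(\psi_z)>0$. As $Q_\beta$ is a compact perturbation of a coercive form, (1) follows. The constants are uniform on $I$ by continuity.

For (2), $e=\int_{-\infty}^zE_1$ is a Schwartz function, and we must solve $\rho(\mathsf u+2Wf)=e$ and $\mathsf Lf=E_2-We/\rho$. Since $\rho U_z+W\rho_z=0$, the second condition in (2.3) says that the last right side is orthogonal to $\psi_z$. Take the solution $f$ orthogonal to $\psi_z$. ∎

### 2.2. Formal solutions

Let $\mathbb E=\{j\nu+l:j,l\in\mathbb N_0\}$. A *term of degree $\mu$* is $\tau^\mu$ times a polynomial in $\log\tau$, whose coefficients are numbers or functions. A *series* is a formal sum of terms of degrees $\mu\in\mathbb E$; we call $\mu$ the order. Smooth functions of series are defined by Taylor expansion.

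**Outer series.** For $0\le j\le N$ we seek $(\psi^j,\Theta^j)$, each equal to $h$ times a series with coefficients smooth in $y$. The domain is $(-\infty,1)$ for $j=0$, $(-1,\infty)$ for $j=N$, and $(-1,1)$ otherwise. The order of an outer term is counted without the factor $h$.

In the variables $(\tau,y)$ we have $D=\tau\partial_\tau-y\partial_y$ and $r=1+\tau y$. At order $\mu$, the equations $h^{-1}R_1=h^{-1}R_2=0$ take the form
$$D\psi+\Theta_{yy}=F_1,\qquad (D-\nu)\Theta+\psi=F_2.\tag{2.4}$$
Here $\psi,\Theta$ are the outer terms of order $\mu$, and $F_1,F_2$ are determined by lower orders. Eliminating $\psi$ gives linear ODEs for the coefficients of $\Theta$, with leading part $(1-y^2)\partial_y^2$. The next lemma, proved in Appendix A, deals with the sonic points $y=\pm1$.

**Lemma 2.3.** *Let $F_1,F_2$ be terms of one degree with coefficients in $C^\infty(\mathbb R)$. Then (2.4) has a solution of the same kind, depending linearly and continuously on the data. The number of powers of $\log\tau$ in it is bounded in terms of $\nu$, the degree, and the number of such powers in the data.*

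**Inner series.** For each $1\le j\le N$ we seek a scalar series $Y=Y_j$ with leading term $\beta_j$. Put
$$z=\frac{y-Y}h,\qquad b=b_j=Y+\tau Y',\qquad D_j=\tau(\partial_\tau+b\,\partial_r)=\tau\partial_\tau|_z-\kappa z\partial_z.$$
Then $U=\theta_z$ and $r=1+\tau Y+\tau hz$. From (2.2),
$$\begin{aligned}E_1&:=h\rho R_1=J_z+h\Big(D_j\rho+\frac{(d-1)\tau}r\rho U\Big),\\ E_2&:=R_2=\mathcal B+h\Big(D_j\theta-\frac{(d-1)\tau}{4r}\psi_z\Big).\end{aligned}\tag{2.5}$$

Let $\mathscr P$ consist of the smooth functions $F(z)$ which equal polynomials $F^\pm$ up to Schwartz errors as $z\to\pm\infty$. We seek inner series $(\psi,\theta)$ with coefficients in $\mathscr P$. They *match* if their polynomial parts at $-\infty$ and $+\infty$ are the Taylor expansions of $(\psi^{j-1},\Theta^{j-1}/h)$ and $(\psi^j,\Theta^j/h)$, respectively, at $y=Y+hz$.

**Proposition 2.4.** *There are matching inner and outer series which solve the equations to all orders. The inner $(\psi,U)$ has leading term $(\psi_{\beta_j},U_{\beta_j})$. All coefficients are smooth in $\boldsymbol\beta$, and the number of powers of $\log\tau$ at each order is bounded independently of $N$.*

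*Proof.* We first derive two balance laws. For $F\in\mathscr P$ let
$$[F]=F^+(0)-F^-(0),\qquad \int^*F=\int(F-F^+1_{z>0}-F^-1_{z<0})\,dz.$$
Then $\int^*F_z=[F]$ and $\int^*D_jF=(\tau\partial_\tau+\kappa)\int^*F$. The function
$$\Pi=UJ+\frac{\rho^{1+\sigma}-1}{1+\sigma}-\tfrac14\rho\psi_{zz}-\mathcal B$$
satisfies $\Pi_z=(\rho-1)\mathcal B_z+UJ_z$. It has no constant or linear part in $(\psi,U)$. Using $(D_j\theta)_z=(D_j-\kappa)U$, we obtain
$$\int^*E_1=h\mathcal C_1,\qquad \int^*\big((\rho-1)\partial_zE_2+UE_1\big)=h\mathcal C_2,\tag{2.6}$$
where
$$\begin{aligned}\mathcal C_1&=h^{-1}[J]+\int^*\Big(D_j\rho+\frac{(d-1)\tau}r\rho U\Big),\\ \mathcal C_2&=h^{-1}[\Pi]+\tau\partial_\tau\int^*(\rho-1)U+(d-1)\tau\int^*\Big(\frac{\rho U^2}r-(\rho-1)\Big(\frac{\psi_z}{4r}\Big)_z\Big).\end{aligned}$$
From now on, $[J]$ and $[\Pi]$ are computed from the expanded outer series. Then (2.6) holds through any order to which $\psi$ and $U$ match. The outer $\psi,U$ contain a factor $h$, so $h^{-1}[J]$ and $h^{-2}[\Pi]$ are series.

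We use induction on $\mu\in\mathbb E$. Assume that the outer equations, $E_1=E_2=0$, the matching, and $\mathcal C_1=\mathcal C_2=0$ hold at all orders below $\mu$. For $\mu=0$, Steps 1 and 2 are replaced by the choice of the soliton and $b=\beta_j$; then $E_1,E_2,\mathcal C_2$ vanish at order zero.

*Step 1: the inner equations.* Because of the factor $h$, the expanded outer $\psi,U$ are already known through order $\mu$. Using fixed cutoffs, choose inner terms of $\psi,U$ of order $\mu$ with these polynomial parts.

At order $\mu$, the polynomial parts of $E_1,E_2$ are the expansions of the outer $h\rho R_1,R_2$. These vanish by the induction hypothesis. So $E_1,E_2$ have Schwartz coefficients at order $\mu$. They satisfy (2.3) by (2.6), since $h\mathcal C_1$ and $h\mathcal C_2$ vanish through order $\mu$. Lemma 2.2(2) removes them by a Schwartz correction.

*Step 2: the speed.* Add to $b$ a scalar term $\dot b$ of degree $\mu$, and add $\dot b\,\partial_\beta(\psi_\beta,U_\beta)$ to $(\psi,U)$. This does not change $E_1,E_2$ at order $\mu$. It changes $\mathcal C_2$ at that order by $P'(\beta_j)\tau\partial_\tau\dot b$. Since $\mu>0$ and $P'\ne0$, we can make $\mathcal C_2$ vanish at order $\mu$. The relation $b=Y+\tau Y'$ gives the new term of $Y$. The new term of the inner $\theta$ is now known up to a function of $\tau$.

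*Step 3: the outer equations.* Matching $\theta$ at both ends is possible exactly when the jump of the new outer term $\Theta$ at $y=\beta_j$ has a prescribed value. It then fixes the free function of $\tau$. The equation $\mathcal C_1=0$ prescribes the jump of $\Theta_y-\beta_j\psi$. By (2.4), this is $(1-\beta_j^2)$ times the jump of $\Theta_y$, plus known terms. So we must solve (2.4) for $0\le j\le N$, with prescribed jumps of the Cauchy data at the points $\beta_j$.

The ODEs are regular on $(-1,1)$. There the jumps determine the differences of consecutive solutions, and hence the difference $Z$ between the solutions for $j=N$ and $j=0$. Denote the left side of (2.4) by $\mathcal A$ and the right sides by $F^j$. Take a smooth $\eta_0$ equal to $0$ for $y\le-1/2$ and to $1$ for $y\ge1/2$.

The function $F^0+\mathcal A(\eta_0Z)$ equals $F^0$ for $y\le-1/2$ and $F^N$ for $y\ge1/2$, so it extends smoothly to $\mathbb R$. Let $\widetilde Z$ be the corresponding solution from Lemma 2.3. We take $\widetilde Z-\eta_0Z$ for $j=0$ and $\widetilde Z+(1-\eta_0)Z$ for $j=N$. The known differences give the other solutions.

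Each step is smooth in $\boldsymbol\beta$. Solving the regular ODEs and summing the differences create no new powers of $\log\tau$. Such powers arise only from products of lower order terms and from one application of Lemma 2.3 at each order. Their number is therefore bounded independently of $N$. ∎

### 2.3. Approximate solutions and error estimates

Let $M\ge30\kappa$ and truncate all series, including $Y_j$, after order $M$. Define $\Gamma(\boldsymbol\beta)$ as the list of coefficients of
$$(\Theta^0,\Theta^0_y)|_{y=-2}\qquad\text{and}\qquad(\Theta^N,\Theta^N_y)|_{y=2}.$$
By Proposition 2.4, $\Gamma$ is smooth and takes values in $\mathbb R^{m_0}$, where $m_0$ depends only on $d,\sigma,M$. The ODEs are regular for $|y|>1$. By induction on the order, $\Gamma$ determines the truncated outer series there.

**Near the solitons.** Use the inner $(\psi,\theta)$ for $|z|\le h^{-1/2}$ and the appropriate outer ones for $|z|\ge2h^{-1/2}$. Interpolate with a cutoff in $h^{1/2}z$.

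By matching, the polynomial parts at order $\mu$ have degree at most $\mu/\nu$. Thus an inner term of order $\mu$ is $\prec\tau^{\mu/2}$ for $|z|\le2h^{-1/2}$. By Taylor's formula, the inner residuals and the difference of the two expansions in the overlap are $\prec\tau^{M/2}$. The same holds after applying $\partial_z$ and $D_j$. The outer residuals are $\prec\tau^M$ for bounded $y$.

**Outside the cone.** Choose a radial function $0<\ell\le|r-1|$, smooth off $S$ and equal to $|r-1|$ for $r\ge1/2$. Put $\ell_1=\ell/\langle\ell\rangle$ and $\zeta=\tau/\ell$. Let $\mathcal S$ be the algebra of smooth radial functions on $\{2\tau\le\ell_1\}$ satisfying $|D^i\partial^\iota F|\lesssim\ell^{-|\iota|}$ for all $i,\iota$. The next lemma is proved in Appendix A.

**Lemma 2.5.** *For $|r-1|\le1/2$, the outer terms $\psi,\Theta$ of order $\mu$ satisfy $\psi,\ \Theta,\ \zeta^{-2}D\psi\in\ell_1^{\mu+\nu-\delta}\mathcal S$ for every $\delta>0$.*

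By Taylor's formula, the truncated outer series $(\psi^{\rm out},\Theta^{\rm out})$ therefore has
$$R_1\in\ell_1^M\zeta^2\mathcal S,\qquad R_2\in\ell_1^M\mathcal S.\tag{2.7}$$
Take a cutoff $\eta(r)$ equal to $1$ near $S$ and independent of $\boldsymbol\beta$. Choose its support disjoint from those of $\psi_*,\theta_*$, and so thin that $|\psi^{\rm out}|\le1/2$ on it. Start from
$$\psi=\eta\psi^{\rm out}+\psi_*,\qquad \Theta=\eta\Theta^{\rm out}+\nu^{-1}G(e^{\psi_*})+h\theta_*.$$
Then (2.7) still holds, and $R_1,R_2\in\zeta^2\mathcal S$ outside $\operatorname{supp}\eta$.

Suppose $R_1,R_2\in\ell_1^M\zeta^\mu\mathcal S$ with $0<\mu\ne\nu$. At each fixed $x$, solve
$$D\dot\psi=-R_1,\qquad (D-\nu)\dot\Theta=-R_2-G(e^{\psi+\dot\psi})+G(e^\psi).$$
Integrate the first equation from $\tau=0$. Integrate the second from $\tau=0$ if $\mu>\nu$, and from $\tau=\ell_1/2$ if $\mu<\nu$. Then $\dot\psi,\dot\Theta\in\ell_1^M\zeta^\mu\mathcal S$. All remaining terms of (2.2) contain $\tau^2$ and two spatial derivatives, so the corrected residuals belong to $\ell_1^M\zeta^{\mu+2}\mathcal S$. The same step works with $\mu=0$ under (2.7).

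Apply it first with $\mu=0$ on $\operatorname{supp}\eta$ only. This is legitimate because the residuals vanish in the gap between the supports. Then apply it everywhere with $\mu=2,4,\dots$, lowering $\mu$ by one if it equals $\nu$. After finitely many steps the residuals lie in $\ell_1^M\zeta^M\mathcal S=\tau^M\langle\ell\rangle^{-M}\mathcal S$.

Finally, cut off the sum of the corrections in the region $1/4\le\tau/\ell_1\le1/2$, where it is $O(\tau^M)$. This defines $V$ on $(0,\tau_0]\times\mathbb R^d$, with
$$|(\varepsilon\partial)^\iota R|\lesssim(\tau/\langle x\rangle)^{M/3}\quad\text{for all }\iota,\qquad \rho\le C.\tag{2.8}$$

**Bounds on $V$.** Let $\mathcal I_j=\{|y-\beta_j|\le c\}$, where $c$ is small compared with the gaps between $-1,\beta_1,\dots,\beta_N,1$. Put $\delta=\frac12\min\{1,\nu\}$. On $\mathcal I_j$,
$$D_j^i\partial_z^l(\psi-\psi_{\beta_j},\,U-U_{\beta_j})\prec\tau^\delta\langle z\rangle^{-2}+h^{1+l}\qquad(i\le1,\ l\le3).\tag{2.9}$$
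The first term bounds the Schwartz corrections. The second bounds the outer terms and their Taylor polynomials in $hz$.

Outside the sets $\mathcal I_j$, Lemma 2.5 and the construction give, uniformly,
$$|U|+|D\psi|+\tau(|\psi_r|+|U_r|+|U|/r)=o(1),\qquad D^i\partial_y^l(\psi,U)\prec h\ \text{ if }|y|\le2.\tag{2.10}$$
Items (2)–(4) of Proposition 2.1 follow from these bounds and the construction.

### 2.4. Energy estimate

Define the real-linear operator
$$\mathcal Lw=i\varepsilon w_\tau+\tfrac{\varepsilon^2}2\Delta w-(G(\rho)+R)w-2\rho^\sigma V\operatorname{Re}(w/V).$$
Its coefficients and their spatial derivatives are bounded on compact time intervals. Let $\mathcal U(\tau,\tau')$ be the propagator of $\mathcal Lw=0$ on radial functions.

**Proposition 2.6.** *There is $\gamma_0$, depending only on $d,\sigma,\sup\psi_*$, such that*
$$\|\mathcal U(\tau,\tau')\|_{H^1\to H^1}\lesssim(\tau')^{-\gamma_0},\qquad 0<\tau'\le\tau\le\tau_0.$$

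*Proof.* It suffices to treat Schwartz solutions. Write $w=V\phi$, $\phi=f+ig$ and $m=\rho r^{d-1}$. Then $\mathcal Lw=i\varepsilon V\mathcal T\phi$, where
$$\mathcal T\phi=(\partial_\tau+U\partial_r)\phi+\frac i\varepsilon\Big(-\frac{\varepsilon^2}{2m}(m\phi_r)_r+2\rho^\sigma f\Big).$$
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and real inner product of $L^2(m\,dr)$. Put
$$\Omega(\phi,\phi')=\operatorname{Im}\int\bar\phi\phi'm\,dr,\qquad \|\phi\|_E^2=\int\big(\varepsilon^2|\phi_r|^2+\rho^\sigma f^2+h^2|\phi|^2\big)m\,dr.$$
Let $\|\cdot\|_j$ be the last norm restricted to $\mathcal I_j$. Each product in $\Omega$ contains one real and one imaginary part. Hence, on any subset of $\{|y|\le1\}$,
$$|\Omega(\phi,\phi')|\le Ch^{-1}\|\phi\|_E\|\phi'\|_E.\tag{2.11}$$

*Step 1: differential identities.* Choose $\mathsf b\in C_c^\infty(-1,1)$ with $0\le\mathsf b\le\max I$, $\mathsf b=\beta_j$ on $\mathcal I_j$, and $|\mathsf b'|\le C$. The bound on $\mathsf b'$ is independent of $N$ because the value $\beta_j$ is prescribed near the point $y=\beta_j$.

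Let $B(\tau,r)$ be smooth, equal to $b_j(\tau)$ on $\mathcal I_j$, and equal to $U$ for $|y|\ge1$. We can choose it so that $B-\mathsf b(y)=o(1)$ for $|y|\le1$, together with its $D$ and $\partial_y$ derivatives. Set
$$\partial_B=\partial_\tau+B\partial_r,\qquad W=U-B,\qquad \omega=\frac{(mW)_r}m=\frac{R_1}\tau-\partial_B\log m-B_r.$$
The functions $W,\omega$ are supported in $|y|\le1$, where $\rho\ge1/C$. By (2.8)–(2.10), for small $\tau$,
$$|B_r|+|\partial_B\log m|+|\partial_B\psi|+|\partial_BW|+|\omega|+\varepsilon|\omega_r|\le C/\tau.\tag{2.12}$$

Consider the quadratic form
$$Q(\phi)=\int\big(\tfrac{\varepsilon^2}2|\phi_r|^2+2\rho^\sigma f^2+2\varepsilon Wfg_r\big)m\,dr=\langle H\phi,\phi\rangle,$$
with $H$ symmetric. Integration by parts gives
$$\mathcal T\phi=\partial_B\phi+\tfrac i\varepsilon H\phi-\omega f.\tag{2.13}$$
We have $Q(\phi,iH\phi)=0$, $[\partial_B,\partial_r]=-B_r\partial_r$, and $\frac d{d\tau}\int F\,dr=\int(\partial_BF+B_rF)\,dr$. Therefore (2.12) and (2.13) imply, for any smooth $\phi$,
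$$\Big|\frac d{d\tau}Q(\phi)-2Q(\phi,\mathcal T\phi)\Big|\le\frac C\tau\|\phi\|_E^2.\tag{2.14}$$
Since $m_\tau+(mU)_r=mR_1/\tau$, we also have
$$\Big|\frac d{d\tau}(h^2\|\phi\|^2)-2h^2\langle\phi,\mathcal T\phi\rangle\Big|\le\frac C\tau\|\phi\|_E^2,\tag{2.15}$$
$$\frac d{d\tau}\Omega(\phi,\phi')=\Omega(\mathcal T\phi,\phi')+\Omega(\phi,\mathcal T\phi')+\tau^{-1}\Omega(\phi,R_1\phi').\tag{2.16}$$
In (2.15) we used $h^2\varepsilon^{-1}|fg|=\tau^{-1}|f||hg|$ and $\rho\le C$.

*Step 2: translation modes.* Take smooth functions $\chi_j(y)$ with $\sum_{j=0}^N\chi_j^2=1$. For $j\ge1$, let $\chi_j$ be supported in $\mathcal I_j$ and equal to $1$ near $\beta_j$. Define
$$Z=\varepsilon V_r/V=\tfrac\varepsilon2\psi_r+iU,\qquad e_j=\varepsilon^{-1/2}\chi_jZ.$$
The set $\mathcal I_j$ has length $\lesssim h^{-1}$ in $z$. So the second term of (2.9) is $o(1)$ in $L^2(dz)$, and
$$\|e_j\|+\|e_j\|_E+\|D_je_j\|\le C.$$
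We claim that
$$\mathcal Te_j=\frac\kappa{2\tau}e_j+\mathsf r_j,\qquad \|\mathsf r_j\|_E+|\Omega(\mathsf r_j,e_j)|=o(h/\tau),\qquad |Q(\phi,e_j)|\le Ch\|\phi\|_j.\tag{2.17}$$

Differentiating (2.1) in $r$ gives $\mathcal LV_r=\frac{(d-1)\varepsilon^2}{2r^2}V_r+R_rV$. This contributes to $\mathsf r_j$ a term of size $\lesssim\varepsilon=o(h/\tau)$, in both $\|\cdot\|$ and $\|\cdot\|_E$. The other contribution is
$$\varepsilon^{-1/2}\Big\{Z(\partial_\tau+U\partial_r)\chi_j-\frac{i\varepsilon}2\Big(Z\,\frac{(m\,\partial_r\chi_j)_r}m+2Z_r\,\partial_r\chi_j\Big)\Big\}.$$
On its support, $\operatorname{Re}Z\prec h^2$ and $\operatorname{Im}Z\prec h$, also after differentiation in $y$. The real and imaginary parts of the braces are thus $\prec h^2/\tau$ and $\prec h/\tau$. The support has length $\lesssim\tau$ in $r$, so this contribution has $E$-norm $\prec h^{3/2}/\tau$. On the same set, $e_j$ has $E$-norm $\prec h^{3/2}$. With (2.11), this proves the bounds on $\mathsf r_j$.

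For the last bound in (2.17), write
$$Q(\phi,e_j)=\int f\,\operatorname{Re}(He_j)\,m\,dr+\int\varepsilon g_r\big(\tfrac\varepsilon2\partial_r\operatorname{Im}e_j+W\operatorname{Re}e_j\big)m\,dr.$$
By (2.13), $\operatorname{Re}He_j=\varepsilon\operatorname{Im}(\mathcal Te_j-\partial_Be_j)$, which has norm at most $Ch$. The bracket in the second integral equals
$$\tfrac12\varepsilon^{-1/2}\{\chi_j(U_z+W\psi_z)+U\partial_z\chi_j\},\qquad\text{and}\qquad U_z+W\psi_z=hR_1-hD_j\psi-\frac{(d-1)\varepsilon U}r$$
by (2.5). Its norm is at most $Ch$ by (2.9). This proves (2.17).

*Step 3: coercivity.* Let $\Lambda_j(\phi)=\varepsilon^{-1/2}\int f\,\mathsf k(z)\,m\,dr$, with $z=(y-Y_j)/h$. Then $\Lambda_j(e_j)\ge1/C$, so we can decompose uniquely
$$\phi=\xi+\sum_jq_je_j,\qquad \Lambda_j(\xi)=0,\qquad |q_j|\le C\|\phi\|_j,$$
with real $q_j$. Put $p_j=\Omega(\xi,e_j)$. The modified energy is
$$\mathcal E=Q(\xi)+h^2\|\xi\|^2+\sum_j\big(4Ap_j^2+h^2q_j^2\big).$$

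Now write $\xi=f+ig$. Regard $f_j=\varepsilon^{1/2}\chi_jf$ and $\mathsf u_j=\varepsilon^{3/2}\chi_jg_r$ as functions of $z$. Integration by parts gives
$$p_j=\varepsilon^{-1/2}\int\chi_jUf\,m\,dr+\tfrac12\varepsilon^{1/2}\int(\rho-1)(\chi_jr^{d-1}g)_r\,dr.$$
The terms in which $g$ is not differentiated are $\prec(h^{1/2}+\tau)\|\xi\|_j$. By (2.9),
$$2p_j=\mathsf p(f_j,\mathsf u_j)+o(1)\|\xi\|_j,\qquad \mathsf l(f_j)=o(1)\|\xi\|_j.$$

Localize $Q$, as a form in $(f,\varepsilon g_r)$, with the partition $\chi_j^2$. The localization error is $o(1)\|\xi\|_E^2$. For $j\ge1$ the localized form is $Q_{\beta_j}(f_j,\mathsf u_j)+o(1)\|\xi\|_j^2$, and Lemma 2.2(1) applies. On $\operatorname{supp}\chi_0\cap\operatorname{supp}W$ we have $\rho=1+o(1)$ and $|W|\le\max I+o(1)<1$, so the form for $j=0$ is pointwise coercive. Summing over the disjoint sets $\mathcal I_j$, we obtain
$$C^{-1}\mathcal E\le\|\xi\|_E^2+h^2\sum_jq_j^2\le C\mathcal E,\qquad |p_j|\le C\|\xi\|_j.\tag{2.18}$$

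*Step 4: growth of the energy.* Suppose $\mathcal T\phi=0$ and put $\tilde q_j=q_j'+\frac\kappa{2\tau}q_j$. Then
$$\mathcal T\xi=-\sum_j(\tilde q_je_j+q_j\mathsf r_j).$$
Differentiate $\Lambda_j(\xi)=0$, use $(\partial_\tau+U\partial_r)f=\operatorname{Re}\mathcal T\xi-\frac\varepsilon{2m}(mg_r)_r$, and integrate by parts. This gives $|\Lambda_j(\mathcal T\xi)|\le C\varepsilon^{-1}\|\xi\|_j$. With $n_j=\|\xi\|_j+h|q_j|$, it follows that
$$h|\tilde q_j|+h|q_j'|\le Cn_j/\tau.$$
Since $\Omega(e_i,e_j)=0$ for all $i,j$, identity (2.16) gives
$$p_j'=-q_j\Omega(\mathsf r_j,e_j)+\frac\kappa{2\tau}p_j+\Omega(\xi,\mathsf r_j+\tau^{-1}R_1e_j).$$
Thus $|p_j'|\le Cn_j/\tau$ by (2.11) and (2.17). Similarly, (2.17) yields
$$|Q(\xi,\mathcal T\xi)|+h^2|\langle\xi,\mathcal T\xi\rangle|\le C\sum_j\big(h|\tilde q_j|+|q_j|\,\|\mathsf r_j\|_E\big)\|\xi\|_j\le\frac C\tau\sum_jn_j^2.$$
Together with (2.14), (2.15) and (2.18), these estimates give
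$$|\mathcal E'|\le C\mathcal E/\tau,$$
with $C$ independent of $N$ and $M$.

Finally, $h\|\phi\|_E\lesssim\mathcal E^{1/2}\lesssim\|\phi\|_E$ and $h\varepsilon\|w\|_{H^1}\lesssim\|\phi\|_E\lesssim\|w\|_{H^1}$. Gronwall's inequality completes the proof. ∎

**Lemma 2.7.** *There is $\gamma_1$, depending only on $\gamma_0,\kappa,K$, such that $\|\mathcal U(\tau,\tau')\|_{X\to X}\lesssim(\tau')^{-\gamma_1}$ for $0<\tau'\le\tau\le\tau_0$.*

*Proof.* We use the interpolation inequality [17]
$$\|\langle x\rangle^{K-l}F\|_{H^l}\lesssim\|\langle x\rangle^KF\|_{L^2}^{1-l/K}\|F\|_{H^K}^{l/K},\qquad0\le l\le K.\tag{2.19}$$
The operators $\Delta^{K/2}$ and $\langle x\rangle^K$ preserve radial symmetry. Each spatial derivative of a coefficient of $\mathcal L$ costs at most $\varepsilon^{-1}$. Hence
$$\|[\mathcal L,\Delta^{K/2}]w\|_{H^1}\lesssim\varepsilon^{-K-1}\|w\|_{H^{K+1}}^{1-1/K}\|w\|_{H^1}^{1/K},\qquad \|[\mathcal L,\langle x\rangle^K]w\|_{H^1}\lesssim\|w\|_X^{1-1/K}\|w\|_{H^{K+1}}^{1/K}.$$
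Apply Duhamel's formula and Proposition 2.6 to $\Delta^{K/2}w$, and take the supremum over $[\tau',\tau]$. Young's inequality absorbs the highest norm at the price of a fixed negative power of $\tau'$. This gives the bound in $H^{K+1}$. The same argument for $\langle x\rangle^Kw$ gives it in $X$. ∎

### 2.5. Nonlinear estimate and proof of Proposition 2.1

The function $V+w$ solves (1.4) if and only if
$$\mathcal Lw=\mathcal N(w)-R(V+w),\qquad \mathcal N(w)=\rho^\sigma V\big\{G(|1+\phi|^2)(1+\phi)-2\operatorname{Re}\phi\big\},\quad \phi=\frac wV.$$
The expression in braces is smooth for $|\phi|<1$ and vanishes to second order at $0$. By (2.19) and the Sobolev embedding,
$$|\partial^\iota w|\lesssim\|w\|_X|V|\qquad(|\iota|\le K/2).$$
In a derivative of $\mathcal N(w)$ of order at most $K+1$, at most one factor $w$ carries more than $K/2$ derivatives. We keep the factor with the most derivatives in weighted $L^2$ and use the pointwise bound for the others. For $w,w'$ small in $X$, this gives
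$$\|\mathcal N(w)-\mathcal N(w')\|_X\lesssim\varepsilon^{-K-1}(\|w\|_X+\|w'\|_X)\|w-w'\|_X.$$

Now fix
$$\gamma_2=\gamma_1+(K+2)\kappa+1,\qquad M=6\gamma_2+30\kappa.$$
These numbers, and therefore $m_0$, are independent of $N$. By (2.8),
$$\|RV\|_X+\|R\|_{X\to X}\lesssim\varepsilon^{-K-1}\tau^{2\gamma_2}.$$
Consider the integral equation
$$w(\tau)=-i\int_0^\tau\mathcal U(\tau,\tau')\{\mathcal N(w)-R(V+w)\}(\tau')\,\frac{d\tau'}{\varepsilon(\tau')}\tag{2.20}$$
on the set of measurable $w$ with $\|w(\tau)\|_X\le\tau^{\gamma_2}$. By Lemma 2.7, the right side has norm $\lesssim\tau^{\gamma_2+2}$. Its Lipschitz constant in the weighted supremum norm is $\lesssim\tau_0^2$. For small $\tau_0$ there is a unique fixed point $w_{\boldsymbol\beta}$, and it is continuous in $\tau$.

Suppose $\boldsymbol\beta_i\to\boldsymbol\beta$. Then $V_{\boldsymbol\beta_i}(\tau)\to V_{\boldsymbol\beta}(\tau)$ in $\Sigma^k$ by dominated convergence. The embedding $X\subset\Sigma^k$ is compact, and the equation gives equicontinuity in time. So any subsequence of $w_{\boldsymbol\beta_i}$ has a further subsequence converging in $\Sigma^k$, locally uniformly on $(0,\tau_0]$. The limit satisfies the differential equation and the same bound. Since $\gamma_2>\gamma_1$, it satisfies (2.20) and equals $w_{\boldsymbol\beta}$. This proves item (1) and completes the proof of Proposition 2.1. ∎

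## 3. Proof of Theorem 1.5: Non-uniqueness

Take $N=m_0+n$. The differential of $\Gamma:\mathcal O_N\to\mathbb R^{m_0}$ attains its maximal rank on a nonempty open set. By the constant rank theorem, there is an embedding $[0,1]^n\ni\alpha\mapsto\boldsymbol\beta(\alpha)\in\mathcal O_N$ along which $\Gamma$ is constant. Let $v_\alpha=V_\alpha+w_\alpha$ be the corresponding solutions from Proposition 2.1.

**The solutions are distinct.** By items (1) and (4), $|v_\alpha|\to1$ uniformly near a point $y\in(-1,1)$ if and only if $y$ is not an entry of $\boldsymbol\beta(\alpha)$. So $v_\alpha$ determines $\alpha$. Uniqueness for the Cauchy problem shows that $\alpha\mapsto v_\alpha(\tau_0)$ is injective.

**They are asymptotic to each other.** By item (3), $F=V_\alpha-V_{\alpha'}$ is supported in the shell $|r-1|\le2\tau$, whose measure is $O(\tau)$. Items (1) and (2) give the first estimate in (1.5). They also give
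$$\|F(\cdot+x')-F\|_{L^2}^2\lesssim\min\{|x'|\,\|F\|_{L^\infty}\|\nabla F\|_{L^1},\ \tau\}\prec\min\{|x'|,\tau\}.$$
Integration against $|x'|^{-d-2s}dx'$ yields $\|F\|_{\dot H^s}^2\prec\tau^{1-2s}$ for $0<s<1/2$. This proves (1.5).

**The final state.** Let $\nu<2$. On compact sets disjoint from $S$, the spatial derivatives of $\psi$ and $\Theta$ stay bounded as $\tau\to0$. By (2.2) and the bounds on the residuals, $D\psi=O(\tau^2)$ there. Hence
$$\psi=\psi_\infty+O(\tau^2),\qquad D\theta=-h^{-1}G(e^{\psi_\infty})+O(\tau^{2-\nu}).$$
It follows that $\theta-G(e^{\psi_\infty})/(\nu h)$ has a limit $\theta_\infty$. The same estimates hold for spatial derivatives, so both limits are smooth off $S$. They are independent of $\alpha$.

Put $\varphi=e^{\psi_\infty/2+i\theta_\infty}$. Since $|V_\alpha|\lesssim\langle x\rangle^{-L}$, dominated convergence gives
$$\|v_\alpha(\tau)-\varphi e^{iG(|\varphi|^2)/(\nu h)}\|_{L^2}\to0.$$
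Outside $\operatorname{supp}\eta$, the corrections to $(\psi,\Theta)$ made in Section 2.3 are $O(\tau^2)=o(h)$. Thus $\varphi=e^{\psi_*/2+i\theta_*}$ there. On $\operatorname{supp}\eta$ we have $|\varphi|^2\le2$, and this support can be taken arbitrarily thin. This completes the proof of Theorem 1.5, and hence of Theorem 1.1. ∎

## Appendix A. Two technical lemmas

### A.1. Proof of Lemma 2.3

Since $\partial_yD=(D-1)\partial_y$, the pair $(\psi,U)$ with $U=\Theta_y$ should satisfy
$$D\psi+U_y=F_1,\qquad (D-\kappa)U+\psi_y=\partial_yF_2.\tag{A.1}$$
Differentiate $l$ times. Let $w_\pm$ be the vectors of coefficients of the powers of $\log\tau$ in $\partial_y^l(\psi\pm U)$. The system becomes
$$\big(l+(y\mp1)\partial_y\big)w_\pm=(\mathsf Aw)_\pm+f_\pm,$$
where $f_\pm$ are smooth and $\mathsf A$ is a constant matrix independent of $l$. The operator on the left has the inverse
$$f\mapsto\int_0^1s^{l-1}f\big(\pm1+s(y\mp1)\big)\,ds.$$
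Its norm is at most $1/l$ on every $C^i([-a,a])$ with $a\ge1$. For $l>2\|\mathsf A\|$, the Neumann series gives a smooth solution on $\mathbb R$.

Integrating $l$ times from $y=0$, we solve (A.1) up to polynomials in $y$ of degree less than $l$. On the coefficient of a given power of $y$, the operators $D$ and $D-\kappa$ act as a constant plus $\partial/\partial(\log\tau)$. Such an operator has a right inverse on polynomials in $\log\tau$ which raises the degree by at most one. Descending induction on the power of $y$ removes the error.

Finally, $\Theta=\int_0^yU\,dy$ solves (2.4) up to a term independent of $y$ in the second equation. That term is removed in the same way. ∎

### A.2. Proof of Lemma 2.5

We use induction on the order. In the region considered, $\zeta=1/|y|$ and $\ell\sim\ell_1$. Write $\mathcal S'=\ell_1^{\mu+\nu-\delta}\mathcal S$. By (2.2) and the induction hypothesis, the right sides of (2.4) satisfy $F_1\in\zeta^2\mathcal S'$ and $F_2\in\mathcal S'$.

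The ODEs for the coefficients have regular singular points at $y=\pm\infty$. By Gronwall's inequality in $\log|y|$ and induction, each coefficient and all its $y\partial_y$ derivatives are bounded by one fixed power of $|y|$. Hence $\psi,\Theta\in\zeta^{-a}\mathcal S'$ for some non-integer $a>0$.

The first equation of (2.4) now gives $D\psi\in\zeta^{2-a}\mathcal S'$. Integrating at fixed $x$ from $\tau=\ell_1/2$, we get $\psi\in\zeta^{-\max\{a-2,0\}}\mathcal S'$. Since $\nu>0$, the second equation gives the same bound for $\Theta$. After finitely many repetitions, $\psi,\Theta\in\mathcal S'$. The first equation then yields $D\psi\in\zeta^2\mathcal S'$. ∎
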